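\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setenumerate[1]{leftmargin=*,label=(\roman*)}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem*{dcj}{Doubling conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\area}{area}
\newcommand{\double}{\mathsf{d}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}

\title[A short proof of the doubling conjecture]{A short proof of the doubling conjecture in dimensions at least five}
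\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact manifold of dimension at least five carries a metric of positive scalar curvature with mean convex boundary whenever its double carries a metric of positive scalar curvature. Frenck obtained this under a splitting condition on fundamental groups and further restrictions. Our argument needs none of these hypotheses and has no case distinctions. It finds one mean convex domain in a covering of the double and turns this domain into the given manifold by surgery.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gromov and Lawson observed that positive scalar curvature (psc) passes from a manifold with mean convex boundary to its double.\footnote{See \cite[Theorem 5.7]{GL80a}, and \cite[Corollary 4.3]{BH23} for boundaries that are not strictly mean convex.} Rosenberg and Weinberger conjectured that this implication can be reversed.

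\begin{dcj}[{\cite[Conjecture 7.1]{RW23}}]
For a compact manifold $M$, the existence of a psc-metric with mean convex boundary on $M$ is equivalent to the existence of a psc-metric on $\double M=M\cup_{\partial M}M$.
\end{dcj}

Frenck \cite[Theorem A]{Fre26} proved the conjecture for spin and for totally nonspin manifolds of dimension $d\ge5$, under two assumptions. First, for every component $N_i$ of $\partial M$, the image of $\pi_1(N_i)$ is a retract of $\pi_1(M)$. Second, either $d\le11$, or all $N_i$ but one have trivial image and, in the spin case, vanishing $\alpha$-invariant. He treats almost spin manifolds under an additional cohomological condition \cite[Theorem B]{Fre26}. We give a simpler proof of both theorems, which uses only the assumption $d\ge5$.

\begin{bigthm}\label{main}
Let $M$ be a compact manifold of dimension $d\ge5$. If $\double M$ admits a psc-metric, then $M$ admits a psc-metric with strictly mean convex boundary. In particular, the doubling conjecture holds for $M$.
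\end{bigthm}

\begin{remark}
The proof in \cite{Fre26} analyses three kinds of tangential $2$-types and modifies the boundary components one at a time. For disconnected boundary it relies on generic regularity of area-minimizers up to dimension $11$ \cite{CMSW25} or on Stolz's theorem \cite{Sto92}, and it repeatedly deforms and reglues metrics using \cite{BH23}. The proof of the first assertion of Theorem~\ref{main} uses none of this. Its inputs are the classical results stated in Section~\ref{sec:prelim}. We make no claim about dimension $4$.
\end{remark}

\begin{remark}
Several ideas below are taken from earlier work.
\begin{enumerate}
\item The surgery scheme is Frenck's: attach a reversed cobordism using the theorem of Lawson--Michelsohn, then cancel the resulting double using that of Gromov--Lawson. He also uses the monotonicity formula to confine a minimizer in a cyclic covering. A related passage from an exhaustion to a compact manifold is made by Chen \cite[Theorem 1.10]{Che26} for $5\le d\le7$.
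\item Exhausting a manifold by mean convex bubbles, and smoothing these by means of their inner equidistants, is due to Gromov \cite[Section 1.4]{Gro14}. Section~\ref{sec:domains} gives a self-contained version of his construction, combined with a conformal change. For orientable manifolds of dimension at most $7$, exhaustions by psc-domains with minimal boundary were constructed by Chen \cite[Proposition 1.11]{Che26}, following Wang--Zhu \cite{WZ26}.
\item Passing to a covering in which a hypersurface separates is a familiar device, see \cite{GL83,CRZ23}.
\end{enumerate}
Our main observation is that the covering of $\double M$ belonging to $\pi_1(M)$ supplies all the information on fundamental groups that the surgery requires, and does so for all boundary components at once.
\end{remark}

\noindent\textbf{Outline of the argument.}
Let $X\to\double M$ be the covering just mentioned. It contains a copy of $M$; for $M=N\times[0,1]$, it is $N\times\bbR$. We multiply the lifted psc-metric by a slowly growing function. This keeps the scalar curvature positive and makes area expensive far away, so a minimization problem produces a compact, strictly mean convex domain $\Omega\supset M$.

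Write $\Omega=M\cup W$. By the choice of $X$, loops in $W$ can be homotoped into $\partial M$ within $X$. Surgery on circles therefore turns $W$ into a cobordism $W'$ which is $1$-connected relative to $\partial M$. Attaching $W'$ to $\partial\Omega$ preserves positive scalar and mean curvature and restores the boundary $\partial M$. Finally, $\Omega\times[0,1]$ yields a cobordism from $\Omega\cup W'$ to $M$, along which the metric can be transported.

\medskip
\noindent\textbf{Outline of the paper.}
Section~\ref{sec:prelim} states the results we quote. The surgery argument is in Section~\ref{sec:criterion} and the construction of $\Omega$ is in Section~\ref{sec:domains}. Section~\ref{sec:proof} combines the two.

\section{Preliminaries}\label{sec:prelim}

Manifolds are smooth and need not be orientable. A \emph{domain} is a codimension $0$ submanifold with smooth, possibly empty, boundary. Mean curvature is the divergence of the outer unit normal $\nu$, so Euclidean balls have $H>0$. We call a metric on a compact manifold \emph{admissible} if $\scal>0$ everywhere and $H>0$ on the boundary. In dimension $d$ we have
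\begin{equation}\label{eq:conformal}
\scal(e^{2w}g)=e^{-2w}\bigl(\scal(g)-2(d-1)\Delta w-(d-1)(d-2)|\nabla w|^2\bigr).
\end{equation}

\subsection{Surgery}

\begin{theorem}[\cite{GL80b,SY79}]\label{thm:GL}
A manifold obtained from a psc-manifold by an interior surgery of codimension at least $3$ has a psc-metric which equals the given one outside a small neighborhood of the surgery sphere.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.1]{LM84}}]\label{thm:LM}
Let $\Omega$ be a compact, strictly mean convex domain in a Riemannian $d$-manifold. Let $C$ be an embedded $k$-disk outside $\Int\Omega$ which meets $\Omega$ orthogonally in $\partial C$. If $k\le d-2$, then a handle with core $C$ can be attached to $\Omega$, within any neighborhood of $\Omega\cup C$, so that the new domain is strictly mean convex.
\end{theorem}

The following consequence also appears in \cite[Section 2.2]{Fre26}. We include a direct proof.

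\begin{cor}\label{cor:handles}
If a compact $d$-manifold $\Omega$ has an admissible metric, then so does any manifold $\Omega'$ obtained from it by attaching a handle of index $k\le d-2$.
\end{cor}

\begin{proof}
Place $\Omega$ in the interior of $\Omega'$, extend the metric arbitrarily to a metric $g$ on $\Omega'$, and let the core $C$ meet $\partial\Omega$ orthogonally. The compact set $C\cap\{\scal(g)\le0\}$ is disjoint from $\Omega$. Choose a cutoff function $\chi\ge0$ which is positive on this set and supported in a thin neighborhood of it, and put $w=-\lambda\chi\dist(\cdot,C)^2$. Along $C$, formula \eqref{eq:conformal} gives
\[\scal(e^{2w}g)=\scal(g)+4(d-1)(d-k)\lambda\chi.\]
For large $\lambda$, the metric $e^{2w}g$ is therefore psc near $\Omega\cup C$, and it equals $g$ on $\Omega$. Now apply Theorem~\ref{thm:LM}.
\end{proof}

\begin{theorem}[{\cite[Theorem 3]{Wal71}}]\label{thm:handles}
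Let $V$ be a compact $q$-dimensional cobordism from $V_0$ to $V_1$, which is a product along their (possibly empty) boundaries. If $(V,V_1)$ is $r$-connected and $r\le q-4$, then $V$ arises from $V_0\times[0,1]$ by attaching handles of index at most $q-r-1$.
\end{theorem}

Call a map $\rho\colon V\to M$ of manifolds \emph{tangential} if $TV$ and $\rho^*TM$ are stably isomorphic. Surgery below the middle dimension gives the following.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{Wal99}}]\label{thm:surgery}
Let $\rho\colon V\to M$ be a tangential map of compact connected manifolds with $\dim V\ge6$.
\begin{enumerate}
\item If $\rho$ is nullhomotopic on an embedded circle in $\partial V$, then a $2$-handle can be attached along this circle so that $\rho$ extends to a tangential map.
\item By finitely many surgeries in the interior of $V$, one can make $\rho$ $3$-connected without changing it on $\partial V$.
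\end{enumerate}
\end{theorem}

\subsection{Bubbles}

Let $(X,g)$ be a Riemannian covering of a closed $d$-manifold. Let $w$ and $h$ be smooth functions such that the positive part $h^+$ has compact support, and put $\omega=e^{(d-1)w}$. For a set $E$ of locally finite perimeter with reduced boundary $\partial^*E$, define
\begin{equation}\label{eq:functional}
\Per(E)=\int_{\partial^*E}\omega,\qquad \cF(E)=\Per(E)-\int_Eh\omega,
\end{equation}
where the integrals are taken with respect to $g$. Thus $\Per$ is the perimeter in the metric $\tilde g=e^{2w}g$, and $\cF$ is the usual functional for prescribing the $\tilde g$-mean curvature $e^{-w}h$. We need only the basic regularity theory, which is valid in every dimension; see \cite[\S\S17, 24, 36, 37]{Sim83} and \cite[Part III]{Mag12}.

\begin{theorem}\label{thm:GMT}
Let $E$ minimize $\cF$. After a change by a null set, $E$ is closed, $\partial E$ is the closure of $\partial^*E$, and the following hold.
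\begin{enumerate}
\item If a domain contained in $E$ touches $\partial E$ at $y$, then $E$ is a smooth domain near $y$, with $\tilde g$-mean curvature $e^{-w}h$.
\item If $|h|\le\Lambda$ and $|\nabla w|\le1$, then $\area_g(\partial^*E\cap B_1(y))\ge c$ for all $y\in\partial E$, where $c>0$ depends only on $(X,g)$ and $\Lambda$.
\end{enumerate}
\end{theorem}

In (i), a tangent cone at $y$ is minimizing and contains a half-space. It is therefore a half-space, and Allard's theorem applies. Part (ii) is the monotonicity formula: the generalized $g$-mean curvature $h-(d-1)\partial_\nu w$ of $\partial^*E$ is bounded by $\Lambda+d-1$.

\section{A criterion for the doubling conjecture}\label{sec:criterion}

\begin{lemma}\label{lem:criterion}
Let $M$ and $\Omega$ be compact connected manifolds of dimension $d\ge5$ with $M\subset\Int\Omega$, and put $W=\Omega\setminus\Int M$. Assume that there is a tangential retraction $\rho\colon\Omega\to M$ with the following property:
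\begin{itemize}
\item[$(*)$] For every path $\alpha$ in $W$ with endpoints on $\partial M$, the path $\rho\circ\alpha$ is homotopic in $M$, relative to its endpoints, to a path in $\partial M$.
\end{itemize}
If $\Omega$ has an admissible metric, then so does $M$.
\end{lemma}

\begin{proof}
Let $V=\Omega\times[0,1]$ with corners rounded, and extend $\rho$ to a tangential map $V\to M$ using the projection. We have
\[\partial V=M\cup_{\partial M}W\cup_{\partial\Omega}\Omega,\]
where $M\cup W$ is the top of the cylinder and the last piece consists of its side and bottom.

Every component $W_i$ of $W$ contains a component $N_i$ of $\partial M$ because $\Omega$ is connected, and it contains only one by $(*)$. Choose a base point in $N_i$ and finitely many generators $a_{ij}$ of $\pi_1(W_i)$. By $(*)$, there are loops $b_{ij}$ in $N_i$ with $\rho_*(a_{ij}b_{ij}^{-1})=1$. Represent the classes $a_{ij}b_{ij}^{-1}$ by disjoint embedded circles in $\Int W\subset\partial V$, and attach $2$-handles along them by Theorem~\ref{thm:surgery}(i). We obtain a tangential map $V'\to M$ with
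\[\partial V'=M\cup_{\partial M}Q,\qquad Q\coloneqq W'\cup_{\partial\Omega}\Omega,\]
where $W'$ is the result of surgery on these circles.

In $\pi_1(W_i')$ we have $a_{ij}=b_{ij}$, so $\pi_1(N_i)\to\pi_1(W_i')$ is onto. Hence $(W',\partial M)$ is $1$-connected. By Theorem~\ref{thm:handles} with $q=d$ and $r=1$, the manifold $Q$ arises from $\Omega$ by attaching handles of index at most $d-2$. Corollary~\ref{cor:handles} gives an admissible metric on $Q$.

Next, use Theorem~\ref{thm:surgery}(ii) to replace $V'\to M$ by a $3$-connected map $V''\to M$ with the same boundary. This map is bijective on $\pi_0$, $\pi_1$ and $\pi_2$, and it is the identity on $M\subset\partial V''$. Hence $(V'',M)$ is $2$-connected. View $V''$ as a cobordism from $Q$ to $M$ which is a product along $\partial Q=\partial M$. By Theorem~\ref{thm:handles} with $q=d+1$ and $r=2$, the manifold $M$ arises from $Q$ by interior surgeries of codimension at least $3$, where a $0$-handle just adds a round sphere. Theorem~\ref{thm:GL} gives a psc-metric on $M$ which agrees with that of $Q$ near the boundary. This metric is admissible.
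\end{proof}

\section{Mean convex domains in coverings}\label{sec:domains}

The manifold $\Omega$ will be provided by the following result.

\begin{prop}\label{prop:domain}
Let $(X,g)$ be a connected Riemannian covering of a closed psc-manifold. Every compact subset of $X$ lies in the interior of a compact domain which has an admissible metric.
\end{prop}

The domain will be a smoothed bubble, and we begin with the smoothing. It is needed only for $d\ge8$, since bubbles are smooth in lower dimensions. The singular set plays no role in it, because points of the boundary nearest to an interior point are regular.

\begin{lemma}[cf.\ \cite{Gro14}]\label{lem:smoothing}
Let $E$ be a compact subset of a complete, connected, noncompact Riemannian manifold, and let $\eta>0$. Suppose that $E$ is a smooth domain with $H\ge\eta$ near every point at which a domain contained in $E$ touches $\partial E$. Then every compact set $K\subset\Int E$ lies in the interior of a compact, strictly mean convex domain.
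\end{lemma}

\begin{proof}
Let $\Ric\ge-\kappa$ on $E$, with $\kappa>0$. Choose $s>0$ smaller than $\eta/(2\kappa)$, than $\dist(K,\partial E)$, and than the injectivity radius at all points of $E$. The set
\[A=\{z\in E:\dist(z,\partial E)\ge s\}\]
is compact and contains $K$ in its interior.

\medskip\noindent\emph{Step 1: Local barriers.}
We claim that near each $x\in\partial A$ there is a smooth function $u$ with $u(x)=0$ and $du_x\ne0$ such that
\begin{equation}\label{eq:barrier}
u<0\ \text{ on }A\setminus\{x\},\qquad \tr_{\ker du_x}\nabla^2u>0.
\end{equation}

The closed ball of radius $s$ about $x$ lies in $E$ and touches $\partial E$ at some point $y$. Let $\gamma\colon[0,s]\to E$ be the radius from $y$ to $x$. Bend the smooth piece of $\partial E$ near $y$ outwards, moving each point $z$ by $\delta\dist(y,z)^2$ along $\nu$. For small $\delta>0$ this gives a hypersurface $S$ with $S\cap E=\{y\}$ whose mean curvature at $y$ exceeds $\eta/2$.

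The minimum of $\dist(x,\cdot)|_{\partial E}$ at $y$ becomes a nondegenerate minimum of $\dist(x,\cdot)|_S$. By the triangle inequality, the same holds with $x$ replaced by $\gamma(t)$ for $0<t\le s$. So $\gamma$ contains no focal point of $S$, and $(z,t)\mapsto\exp_z(-t\nu)$, with $z\in S$, is a local diffeomorphism along $\{y\}\times[0,s]$. Let $H(t)$ be the mean curvature of the parallel hypersurface at $\gamma(t)$ with respect to $-\gamma'$. The Riccati equation gives
\[H'=|\mathrm{II}|^2+\Ric(\gamma',\gamma')\ge-\kappa,\qquad\text{hence}\qquad H(s)\ge\eta/2-\kappa s>0.\]

Regard $t$ as a function near $x$ and put $u=s-t$. The trace in \eqref{eq:barrier} equals $H(s)$. A point $z\in A$ near $x$ is joined to $S$ by a normal geodesic of length $t(z)$. If this geodesic does not end at $y$, then it ends outside $E$, so $t(z)>s$. If it ends at $y$, then $t(z)\ge s$, with equality only for $z=x$. This proves the claim.

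\medskip\noindent\emph{Step 2: Patching.}
We use a regularized maximum of the barriers. Consider, for tangent hyperplanes $\Pi$, the expression
\[\tr_\Pi\nabla^2u+\lambda\,\bigl|du|_\Pi\bigr|^2.\]
At $x$, the first term is positive for $\Pi$ near $\ker du_x$, and $|du|_\Pi|$ is bounded away from zero for all other $\Pi$. So there are $b>0$ and a closed ball $B$ about $x$ on which the expression is at least $b$, for all $\Pi$ and all large $\lambda$. We take $B$ disjoint from $K$ and inside the neighborhood from Step~1. Let $B'$ be the open ball of half the radius. By \eqref{eq:barrier}, for small $a>0$ the function $v=u+a$ satisfies
\begin{equation}\label{eq:v}
v(x)>0,\qquad v\le-a\ \text{ on }A\cap(B\setminus B'),\qquad
\tr_\Pi\nabla^2e^{\lambda v}\ge b\lambda e^{\lambda v}\ \text{ on }B.
\end{equation}

Finitely many of the open sets $B_j'\cap\{v_j>0\}$ cover $\partial A$. From now on, $a$ and $b$ denote the smallest of the corresponding constants. Choose cutoff functions $\chi_j\ge0$ which are supported in $\Int B_j$ and equal to $1$ on $B_j'$, and set
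\[\Phi=\sum_j\chi_je^{\lambda v_j}.\]
On $B'_j$, the $j$-th summand satisfies the last inequality in \eqref{eq:v}. On $A\setminus B_j'$, this summand and its Hessian are $O(\lambda^2e^{-a\lambda})$. Therefore
\[\tr_\Pi\nabla^2\Phi\ge b\lambda\Phi-O(\lambda^2e^{-a\lambda})\qquad\text{on }A.\]
Fix $\lambda$ so large that the right-hand side is positive wherever $\Phi\ge\frac12$, and let $\tau\in(\frac12,1)$ be a regular value of $\Phi$. Since $\Phi>1$ on $\partial A$ and $\Phi=0$ on $K$, the set $\Omega=A\cap\{\Phi\le\tau\}$ is a compact domain containing $K$ in its interior. Its boundary has mean curvature $|\nabla\Phi|^{-1}\tr_{T\partial\Omega}\nabla^2\Phi>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:domain}]
If $X$ is compact, take $X$ itself. Otherwise, let $K$ be a compact domain whose interior contains the given set.

\medskip\noindent\emph{Step 1: The metric.}
Take a finite partition of unity on the base, subordinate to evenly covered balls, and lift it sheet by sheet to a partition of unity $(\psi_j)$ on $X$. Choose $o\in X$ and points $x_j$ in the support of $\psi_j$, and put $f=\sum_j\dist(o,x_j)\psi_j$. Then $f\ge0$, and $f$ is proper because $f-\dist(o,\cdot)$ is bounded. When differentiating $f$ at $x$, we may subtract the constant $\dist(o,x)$ from all coefficients. Hence $\nabla f$ and $\nabla^2f$ are bounded.

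Put $w=\varepsilon f$. Since $\scal(g)$ has a positive lower bound, \eqref{eq:conformal} shows that the complete metric $\tilde g=e^{2w}g$ is psc for small $\varepsilon>0$. We also arrange that $|\nabla w|\le1$. The weight $\omega=e^{(d-1)w}\ge1$ is a proper function.

\medskip\noindent\emph{Step 2: The functional.}
Choose a vector field $Z$ with $|Z|\le1$ which is the outer unit normal along $\partial K$, and choose $\Lambda>0$ with $\Lambda\omega>\dive(\omega Z)$ on $K$. Let $c$ be the constant that Theorem~\ref{thm:GMT}(ii) assigns to $\Lambda$, and put
\[m=1+\Lambda\int_K\omega,\qquad L=\{\omega\le e^{d-1}m/c\}.\]
The set $L$ is compact. Choose a smooth function $h\colon X\to[-\Lambda,\Lambda]$ with
\[h=\Lambda\text{ on }K,\quad h>0\text{ on }L,\quad h=-\Lambda\text{ outside a compact set},\quad\int_Xh^+\omega\le m.\]
To do so, let $h$ fall to a tiny positive constant within a thin collar of $K$, and to $-\Lambda$ outside a neighborhood of $K\cup L$.

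Write $h=h^+-h^-$. The functional from \eqref{eq:functional} becomes
\[\cF(E)=\Per(E)+\int_Eh^-\omega-\int_Eh^+\omega.\]
Under $L^1_{\mathrm{loc}}$-convergence, the first two terms are lower semicontinuous, and the third is continuous and bounded by $m$. By compactness for sets of bounded perimeter, $\cF$ has a minimizer $E$, which we normalize as in Theorem~\ref{thm:GMT}. From $\cF(E)\le\cF(\emptyset)=0$ we get
\begin{equation}\label{eq:energy}
\Per(E)+\int_Eh^-\omega\le m.
\end{equation}

\medskip\noindent\emph{Step 3: The minimizer.}
For $y\in\partial E$ we have $\omega\ge e^{1-d}\omega(y)$ on $B_1(y)$. Theorem~\ref{thm:GMT}(ii) and \eqref{eq:energy} give $ce^{1-d}\omega(y)\le m$, so $\partial E\subset L$. If $E$ were unbounded, it would thus contain infinitely many disjoint unit balls. Their volumes have a positive lower bound, whereas $E$ has finite volume by \eqref{eq:energy}. Hence $E$ is compact.

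Submodularity of the perimeter and the divergence theorem give
\[\Per(E\cup K)-\Per(E)\le\Per(K)-\Per(E\cap K)\le\int_{K\setminus E}\dive(\omega Z).\]
Consequently,
\[0\le\cF(E\cup K)-\cF(E)\le\int_{K\setminus E}\bigl(\dive(\omega Z)-\Lambda\omega\bigr).\]
The integrand is negative, so $K\setminus E$ is a null set. As $E$ is closed, $K\subset E$.

By Theorem~\ref{thm:GMT}(i) and the inclusion $\partial E\subset L$, Lemma~\ref{lem:smoothing} applies to $E\subset(X,\tilde g)$ with $\eta=\min_Le^{-w}h>0$. It yields a compact domain which contains the given set in its interior and on which $\tilde g$ is admissible.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $M$ is connected and has nonempty boundary. The folding map $r\colon\double M\to M$ is a retraction. It is tangential: if we identify $\double M$ with the rounded boundary of $M\times[0,1]$, then $r$ is homotopic to the projection, and $T(\double M)\oplus\bbR\cong r^*TM\oplus\bbR$.

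Let $p\colon X\to\double M$ be the connected covering belonging to the subgroup $\pi_1(M)$ of $\pi_1(\double M)$. The inclusion of $M$ lifts to an embedding $M\subset X$ which is surjective on fundamental groups, and $\rho=r\circ p\colon X\to M$ is a tangential retraction. Lift a psc-metric from $\double M$ to $X$. Proposition~\ref{prop:domain} gives a compact domain $\Omega\subset X$ with an admissible metric and with $M\subset\Int\Omega$. We keep only the component that contains $M$. By Lemma~\ref{lem:criterion}, it remains to verify $(*)$.

Let $\alpha$ be a path in $X\setminus\Int M$ with endpoints on $\partial M$, and let $\tilde\alpha$ be a lift to the universal covering $\widetilde X$. The preimage $\widetilde M\subset\widetilde X$ of $M$ is connected, because $\pi_1(M)\to\pi_1(X)$ is onto. Let $\widetilde N$ be the component of $\partial\widetilde M$ on which $\tilde\alpha$ starts. Suppose that $\tilde\alpha$ ends on a different component. Push its interior off $\widetilde M$ and close it up by a path through $\Int\widetilde M$. The resulting loop crosses the properly embedded hypersurface $\widetilde N$ exactly once. This is impossible, since mod $2$ intersection numbers of loops vanish in the simply connected manifold $\widetilde X$.

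So $\tilde\alpha$ ends on $\widetilde N$, and it is homotopic relative to its endpoints to a path in $\widetilde N$. Projecting this homotopy to $X$ and applying $\rho$ proves $(*)$. Thus $M$ has an admissible metric. The other implication of the conjecture is the classical one recalled in the introduction.
\end{proof}

\end{document}
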